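\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}
\newcommand{\Z}{\mathbf Z}
\newcommand{\T}{\mathbf T}
\newcommand{\E}{\mathbf E}
\newcommand{\bb}{\mathbf b}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\eps}{\varepsilon}
\newcommand{\wh}{\widehat}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Ann}{\operatorname{Ann}}
\newcommand{\vol}{\operatorname{vol}}

\title{The exponent $1/6$ in Roth's theorem with shifted square common difference}
\author{Claude}
\date{Autonomous unpublished manuscript}

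\begin{document}
\begin{abstract}
We show that a subset of $\{1,\ldots,N\}$ with no nontrivial progression $x,\ x+y^2-1,\ x+2(y^2-1)$ has at most $N\exp(-(\log N)^{1/6-o(1)})$ elements. The exponent matches Raghavan's bound for sets with no three-term arithmetic progression at all.
\end{abstract}
\maketitle

\section{Introduction}

How much is lost in Roth's theorem when the common difference must be a value of a given polynomial? We show that for $y^2-1$, at the level of the best exponent in the literature, nothing is lost.

Kelley and Meka \cite{KM} proved that a subset of $\{1,\ldots,N\}$ without three-term progressions has density $\ll\exp(-c(\log N)^{1/12})$. Bloom and Sisask \cite{BS1,BS2} simplified the proof and raised the exponent to $1/9$, and Raghavan \cite{Rag} reached $1/6-o(1)$. By Behrend's construction \cite{Beh}, the exponent is at most $1/2$. Strong bounds are also available for sets without square differences, by work of Green and Sawhney \cite{GS} and a recent preprint giving a power saving \cite{OAI}.

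Much less has been proved for three-term progressions with polynomial difference. Prendiville \cite{Pre} treated perfect powers. Answering a question of Green, Peluse, Sah, and Sawhney \cite{PSS} treated $y^2-1$, saving an iterated logarithm. Kravitz, Kuca, and Leng \cite{KKL} extended this to corners, and Altman and Sawhney \cite{AS} to longer progressions. For the pattern of \cite{PSS}, the strongest bound in the literature is, to our knowledge, the density bound $\exp(-c(\log\log N)^c)$ of \cite[Theorem~1.1]{AS}. Related patterns are studied in \cite{BGS,KMTT}.

\begin{theorem}\label{thm:main}
Let $\eps>0$. If $S\subseteq\{1,\ldots,N\}$ contains no progression
\[x,\quad x+y^2-1,\quad x+2(y^2-1)\qquad(y\ge2),\]
then $|S|\ll_\eps N\exp(-(\log N)^{1/6-\eps})$.
\end{theorem}

One ingredient is Fourier control of the counting operator with polynomial bounds.

\begin{theorem}\label{thm:U2}
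There is an absolute constant $C$ with the following property. Let $N\ge3$ and $0<\delta<1/2$. Let $f_0,f_1,f_2$ be $1$-bounded, with $f_1$ supported on $[-N,N]$ and $f_0,f_2$ on $[-2N,2N]$. If
\[\Big|\sum_x\E_{1\le y\le\sqrt N}f_0(x)f_1(x+y^2)f_2(x+2y^2)\Big|\ge\delta N,\]
then $\|\wh{f_i}\|_\infty\ge(\delta/\log N)^CN$ for $i=0,1,2$.
\end{theorem}

\begin{remark*}
An exponent larger than $1/6$ in Theorem~\ref{thm:main} would improve Raghavan's theorem. We do not treat longer progressions or other polynomials.
\end{remark*}

\section{Notation and key definitions}\label{sec:notation}

We write $e(t)=e^{2\pi it}$, $[X]=\Z\cap[1,X]$ and $[\pm X]=\Z\cap[-X,X]$. For functions on $\Z$, put $\wh f(\theta)=\sum_xf(x)e(-\theta x)$, $f\circ g(h)=\sum_xf(x)g(x+h)$ and $\Delta_hf(x)=f(x)\overline{f(x+h)}$. The uniform probability measure on $A$ is $\mu_A$. We write $jA$ for a sumset and $j\cdot A$ for a dilate. The letter $\ell$ denotes a prime, $\omega(q)$ is the number of primes dividing $q$, and $q(\xi)$ is the denominator of $\xi\in\mathbf Q/\Z$. The large sieve states that $\sum_{q(\xi)\le Q}|\wh f(\theta+\xi)|^2\ll(X+Q^2)\sum|f|^2$ when $\supp f\subseteq[\pm X]$. For a weight $\tau$, let
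\[\Lambda_\tau(f_0,f_1,f_2)=\sum_{x,d}\tau(d)f_0(x)f_1(x+d)f_2(x+2d).\]

Outside Section~\ref{sec:lower}, we fix $0<\eps<1/100$, take $N$ large, and let implied constants depend on $\eps$. Define $L,w,E,\kappa,\gamma$ by
\[\log N=L^{6+6\eps},\qquad w=L^{6+4\eps},\qquad E=\exp(L^{6+5\eps}),\qquad\kappa=\eps/100,\qquad\gamma=L^{-\eps}.\]
Let $p$ be an even integer in $[L,L+2]$, and let $\eta>0$ be a small absolute constant with $1/\eta\in\Z$. The integer $m$ will be a multiple of $8\prod_{\ell\le w}\ell$ with $\log m\ll w$. Let $\Xi$ be the group of $\xi\in\mathbf Q/\Z$ with $q(\xi)$ squarefree and coprime to $m$.

\begin{definition}
For $d\ge1$ and $n=md+1$, set
\[\nu(d)=\frac{2\sqrt n\,1_{n\text{ is a square}}}{\#\{y\bmod m:y^2\equiv1\}}\sum_b\prod_{\ell\mid b}\frac{1-\ell1_{\ell\mid n}}{\ell-1},\]
where $b\le E$ runs over squarefree integers coprime to $m$. Put
\[\mathfrak S(\xi)=\lim_{X\to\infty}\E_{d\in[X]}\nu(d)e(-\xi d),\qquad\nu_Q(d)=\sum_{q(\xi)\le Q}\mathfrak S(\xi)e(\xi d).\]
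\end{definition}

The sum over $b$ is essentially Heath-Brown's approximant to the von Mangoldt function \cite{HB}. It removes prime powers from $\nu_E$. Indeed, we check in Appendix~\ref{sec:circle} that
\begin{equation}\label{eq:model}
\nu_E=\sum_{\substack{q\le E\text{ squarefree}\\(q,m)=1}}\chi_q,\qquad\chi_q=\prod_{\ell\mid q}\chi_\ell,\qquad\chi_\ell(d)=\Big(\frac n\ell\Big)+O\Big(\frac1\ell+1_{\ell\mid n}\Big),
\end{equation}
where $\chi_\ell$ is real, $\ell$-periodic and of mean zero.

\begin{definition}
A \emph{Bohr set} of modulus $r$, length $X$, radius $\rho\le1$ and rank $d=|\Theta|+1$ is a set
\[B=\{x\in r\Z:|x|\le\rho X,\ \|\theta x\|_\T\le\rho\text{ for all }\theta\in\Theta\}.\]
Replacing $\rho$ by $\delta\rho$ gives $B_\delta$. We call $B$ \emph{regular} if $\big||B_{1+\delta}|-|B|\big|\le100d|\delta||B|$ for $|\delta|\le1/(100d)$. Put $\Ann(B)=\{\theta\in\T:\|\theta x\|_\T\le1/10\text{ for all }x\in B\}$.
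\end{definition}

Note that $2\cdot B$ is a Bohr set of the same rank and radius. We use the following standard facts; see \cite[\S4.4]{TV}.
\begin{enumerate}
\item[(B1)] We have $|B|\le4^d|B_{1/2}|$, and $B_\delta$ is regular for some $\delta\in[1/2,1]$. Multiplying the modulus by $t$ and adding $k$ frequencies divides $|B|$ by at most $4^dt(2/\rho)^k$.
\item[(B2)] We have $j\Ann(B)\subseteq\Ann(B_{1/j})$. Any probability measure $\beta$ on $B$ has $|\wh\beta|\ge3/4$ on $\Ann(B)$. If $B$ is regular and $|\wh{\mu_B}(\theta)|\ge1/2$, then $\|\theta x\|_\T\ll d\delta$ on $B_\delta$.
\item[(B3)] If $B$ is regular, $f\ge0$ and $\emptyset\ne V\subseteq B_\delta$, then $\E_{B_{1+\delta}}f*\mu_V\ge(1-O(d\delta))\E_Bf$.
\end{enumerate}

\section{Proof sketch}

Let $S$ have density about $e^{-L}$. As in \cite{PSS}, we compare a count weighted by $\nu$ with an unweighted count. A comparison valid for all bounded functions has an error of size $w^{-c}$, which is far larger than $e^{-L}$. We therefore proceed in two stages.

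The first stage replaces $\nu$ by $\nu_E$, with error $E^{-c}$. This follows from Theorem~\ref{thm:U2}. We prove that theorem by the degree-lowering scheme of \cite{PSS}, but use a Freiman homomorphism $\phi$ in place of a nilsequence. Differencing $\phi(y^2)y^2$ four times produces a biased sum of three bilinear expressions. A positivity argument lets us add and subtract such sums until one expression remains.

For the second stage, we pass to a Bohr set on which $S$ has no density increment, and compare $\nu_E$ with $1$ up to a small \emph{relative} error. Weil's bound shows that the denominators of size $Q$ are governed by $Q^{-1/4}X_Q$, where, roughly,
\[X_Q=\sum_\theta|\wh f(\theta)|^2\Big(\sum_{q(\xi)\le Q}|\wh f(\theta+\xi)|^2\Big)^{1/2}\]
and $f$ is the normalized indicator of $S$. The quantity $X_1=\sum|\wh f|^3$ can be written as $\langle f,g\rangle$ with $|\wh g|=|\wh f|^2$. Hence $X_1\ll\|g\|_p\le\|f\circ f\|_p\ll1$, by the method of Kelley and Meka.

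For larger $Q$ we build $g$ from a random set of primes, containing $\ell$ with probability about $\ell^{-1/3}$. This costs $Q^{1/6}$. Expanding $\|g\|_p^p$ gives $p$ independent random sets. Few primes lie in three of them, so we can condition on residues modulo those primes. The other primes are handled by Cauchy--Schwarz and a level-$k$ inequality, at a cost of $L^{1/2}$ for each prime factor of $q(\xi)$. These factors all exceed $w$, so the total cost is just below $Q^{1/6+1/12}=Q^{1/4}$.

\subsection{Organization of the paper}
Section~\ref{sec:lower} proves Theorem~\ref{thm:U2}, and Section~\ref{sec:model} treats $\nu_E$. The Bohr set is constructed in Section~\ref{sec:spread}, and $X_Q$ is bounded in Section~\ref{sec:max}. Section~\ref{sec:proof} combines these results. The appendices contain the circle method estimates and the level-$k$ inequality.

\section{Degree-lowering with polynomial bounds}\label{sec:lower}

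In this section, $X\lesssim Y$ means $X\le(\log N/\delta)^{O(1)}Y$. We may assume that $N$ exceeds a large power of $\log N/\delta$, since otherwise Theorem~\ref{thm:U2} follows from $\|\wh f\|_\infty\ge\|f\|_\infty$. Gowers norms are taken in $\Z/M\Z$, for a prime $M\in[10N,20N]$, and $\|f\|_r=(N^{-1}\sum|f|^r)^{1/r}$. Put
\[\cD(f_1,f_2)(x)=\E_{y\in[\sqrt N]}f_1(x+y^2)f_2(x+2y^2).\]
The law $\mu$ of $y^2$ satisfies $\int|\wh\mu|^4\ll N^{-1}\log N$. So if $\|f_1\|_2,\|f_2\|_2\ll1$, H\"older's inequality gives
\begin{equation}\label{eq:sarkozy}
\|\wh{\cD(f_1,f_2)}\|_\infty\ll N\log N\cdot\min_i(\|\wh{f_i}\|_\infty/N)^{1/2}.
\end{equation}

\begin{proposition}\label{prop:U3}
Let $f_1,f_2$ be as in Theorem~\ref{thm:U2} and let $f=\cD(f_1,f_2)$. If $\|f\|_{U^3}\gtrsim1$, then $\|\wh f\|_\infty\gtrsim N$.
\end{proposition}

We work in $\Z/M\Z$, write $e_M(t)=e(t/M)$, and let $\bb$ stand for $1$-bounded functions. By Gowers \cite[\S\S6--7]{Gow}, for any constant $k$ there are a set $H$ of size $\gtrsim M$ and a Freiman homomorphism $\phi\colon H\to\Z/M\Z$ of order $k$ with $|\E_xf(x+h)\overline{f(x)}e_M(-2\phi(h)x)|\gtrsim1$ for all $h\in H$. Translating $H$ and $\phi$, we may suppose that $0\in H$, $\phi(0)=0$ and
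\begin{equation}\label{eq:gowers}
|\E_{x}\E_{h\in H}f(h_0+x+h)\bb(x)\bb(h)e_M(-2\phi(h)x)|\gtrsim1.
\end{equation}
Write $H_*$ for $jH-jH$, where the constant $j$ may grow from one occurrence to the next. If $k$ is large enough, $\phi$ extends additively to all these sets. Put
\[\psi(a)=\phi(a)a,\qquad\Phi^\pm(a,b)=\phi(a)b\pm\phi(b)a.\]
A \emph{cutoff} is a function supported on $H_*$ whose normalized Fourier coefficients have absolute sum at most $1$. An example is $1_H\circ1_H/|H|$.

\begin{lemma}\label{lem:split}
Let $\Phi$ be one of $\pm\Phi^\pm$ and let $c\ne0$ be an integer constant. Suppose that $|\E_{a,b}\alpha(a)\beta(b)e_M(c\Phi(a,b))|\gtrsim1$, where $\alpha,\beta$ are supported on $H_*$ and $\|\alpha\|_2,\|\beta\|_2\lesssim1$. Then there is $X\subseteq H_*$ with $|X|\gtrsim M$ such that, on $X\times H_*$, the function $e_M(\Phi(x,z))$ is a linear combination of functions $\bb(x)W(z)$ with $W$ a cutoff. The coefficients have absolute sum $\lesssim1$.
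\end{lemma}
\begin{proof}
Let $H'$ be the set $H_*$ in the hypothesis, and let $\lambda(x)=\E_{b\in H'}e_M(\Phi(x,b))$. Two applications of Cauchy--Schwarz give $\E_{a,a'\in H'}|\lambda(c(a-a'))|^2\gtrsim1$. So $|\lambda|\gtrsim1$ on a set $X$ of size $\gtrsim M$. With $W_0=1_{H'}\circ1_{H'}/|H'|$, we have
\[|\lambda(x)|^2e_M(\Phi(x,z))=\E_{b,b'\in H'}e_M(\Phi(x,z+b-b'))=\frac1{|H'|}\sum_{v\in H_*}e_M(\Phi(x,v))W_0(v-z).\qedhere\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:U3}]
We twice use the fact that $|\E_{x,z}g(x+z)\bb(x)\bb(z)|$ is at most the largest normalized Fourier coefficient of $g$.

\smallskip\noindent\textbf{Step 1: A local quadratic phase.}
We start with the symmetry argument of Green and Tao \cite{GT}. Apply Cauchy--Schwarz in $x$ to \eqref{eq:gowers}, duplicating $h$, and then fix $x+h+h'$. This gives $|\E_{h,h'\in H}\bb(h)\bb(h')e_M(2\Phi^-(h,h'))|\gtrsim1$. Take $X$ from Lemma~\ref{lem:split}. By averaging, \eqref{eq:gowers} persists with $x$ restricted to a translate of $X$. Since
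\[-2\phi(h)x=\psi(x)+\psi(h)-\psi(x+h)+\Phi^-(x,x+h),\]
we obtain $x_0$ and a cutoff $W$, into which we absorb a linear phase, with
\begin{equation}\label{eq:inverse}
|\E_xf(x_0+x)W(x)e_M(-\psi(x))|\gtrsim1.
\end{equation}
Expand $f$. By averaging over $d_0$, we may insert the cutoff $1_H\circ1_H/|H|$, evaluated at $d=y^2-d_0$. We have $\psi(x)=2\psi(x+d)-\psi(x+2d)+2\psi(d)$, and the first two terms can be absorbed into $f_1,f_2$. The function $d\mapsto\E_xW(x)\bb(x+d)\bb(x+2d)$ has Fourier coefficients of absolute sum at most $1$. Thus there is a cutoff $W'$ such that $|\sum_yG(y)|\gtrsim\sqrt N$, where
\[G(y)=1_{[\sqrt N]}(y)\,W'(y^2-d_0)\,e_M(-2\psi(y^2-d_0))\qquad(y\in\Z).\]

\smallskip\noindent\textbf{Step 2: Differencing.}
For $h\in\Z^4$ let $g(h)=N^{-1/2}\sum_y\Delta_{h_1}\cdots\Delta_{h_4}G(y)$. Second differences of $y^2-d_0$ equal $2h_ih_j$, and third differences vanish. So the additivity of $\phi$ and the discrete Leibniz rule give
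\[g(h)=\lambda(h)K(h_1h_2,h_3h_4)K(h_1h_3,h_2h_4)K(h_1h_4,h_2h_3),\]
where $K(a,b)=1_{H_*}(2a)1_{H_*}(2b)e_M(-2\Phi^+(2a,2b))$, and $\lambda$ is defined like $g$ but without the phase in $G$. Fourier expansion of $W'$ and of the interval shows that $\lambda$ is an integral of quadratic phases in $h$ against a complex measure of mass $\lesssim1$.

\smallskip\noindent\textbf{Step 3: Isolating one factor.}
Call a function on $\Z^j$ \emph{positive} if it is positive definite in each variable separately. The function $g$ is positive, and positivity is preserved by products, conjugation, and averaging out a variable. Let $\E^U$ denote expectation over independent integers $u$ with law proportional to $e^{-|u|/U}$. This law has Fourier transform $\asymp(1+U\|\theta\|_\T)^{-2}$. By Herglotz's theorem, positive definite functions $g_1,g_2$ on $\Z$ therefore satisfy
\[\E^Ug_1g_2\gg\E^Ug_1\cdot\E^Ug_2,\qquad\E^U_{u,v}g_1(uv)\gg\E_{h,h'\in[U^2]}g_1(h-h').\]
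Applying these one variable at a time extends them to positive functions. (The first is an analogue of Lovett's subadditivity of analytic rank \cite{Lov}.)

Take $U=N^{1/4}$. For a perfect matching $\pi$ of $[8]$, let $g_\pi(u_1,\ldots,u_8)$ be $g$ evaluated at the four products $u_iu_j$ with $ij\in\pi$. Then $g_\pi$ is positive, and $\E^Ug_\pi\gg|N^{-1/2}\sum G|^{16}\gtrsim1$.

Let $\Pi_0$ consist of the $9$ matchings with no edge between $\{1,2,3,4\}$ and $\{5,6,7,8\}$, and let $\Pi_4$ consist of the $24$ matchings with four such edges. Each matching gives three partitions of $[8]$ into two unions of two edges. Those from $\Pi_0$ are $1234|5678$, nine times, and the $18$ partitions which halve $\{1,2,3,4\}$, once each. Those from $\Pi_4$ are the same $18$ partitions, four times each. Hence
\[1\lesssim\E^U\prod_{\pi\in\Pi_0}g_\pi^4\prod_{\pi\in\Pi_4}\overline{g_\pi}=\E^U\lambda'(u)K(u_1u_2u_3u_4,u_5u_6u_7u_8)^{36}.\]
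Here $\lambda'$ is an integral, of mass $\lesssim1$, of products of $1$-bounded functions of at most four variables each.

Remove $\lambda'$ by applying Cauchy--Schwarz in each variable. By additivity, we find that $e_M(-72\Phi^+(a,b))$, with
\[a=2\prod_{i\le4}(u_i-u_i'),\qquad b=2\prod_{i>4}(u_i-u_i'),\]
has correlation $\gtrsim1$ with a product of two indicator functions. One depends on $(u_i,u_i')_{i\le4}$ and forces $a\in H_*$. The other depends on the remaining variables and forces $b\in H_*$. We may discard the events $u_i=u_i'$ and assume $|u_i|,|u_i'|\lesssim U$. The mean square bound for the fourfold divisor function then shows that $a$ and $b$ have densities on $\Z/M\Z$ of $L^2$-norm $\lesssim1$. So Lemma~\ref{lem:split} applies to $-\Phi^+$.

\smallskip\noindent\textbf{Step 4: Conclusion.}
Let $X$ be the resulting set. In \eqref{eq:inverse}, replace $x$ by $x+z$ with $x\in X$, and use $\psi(x+z)=\psi(x)+\psi(z)+\Phi^+(x,z)$. It follows that $f(x_0+\cdot)W$ has a normalized Fourier coefficient $\gtrsim1$. As $W$ is a cutoff, so does $f$.
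\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:U2}]
Say that $U^s$ \emph{controls} if the hypotheses of the theorem imply $\|f_0\|_{U^s},\|f_2\|_{U^s}\gtrsim1$. Peluse \cite[Theorem~6.1]{Pel} proved that $U^s$ controls for some constant $s$; see \cite[Proposition~7.1]{PSS} for the passage to Gowers norms.

Suppose that $U^s$ controls and $s\ge3$. By Cauchy--Schwarz we may replace $f_0$ by $\overline{\cD(f_1,f_2)}$, so $\|\cD(f_1,f_2)\|_{U^s}\gtrsim1$. Dual-difference interchange \cite[Lemma~6.4]{PSS} then gives $\|\cD(\Delta_hf_1,\Delta_hf_2)\|_{U^3}\gtrsim1$ for $\gtrsim N^{s-3}$ tuples $h\in\Z^{s-3}$. For these $h$, Proposition~\ref{prop:U3} and \eqref{eq:sarkozy} give $\|\Delta_hf_2\|_{U^2}\gtrsim1$. Thus $\|f_2\|_{U^{s-1}}\gtrsim1$. Reflection exchanges $f_0$ and $f_2$, so $U^{s-1}$ controls.

Hence $U^2$ controls, which settles $i=0,2$. For $i=1$, apply this with $f_0=\overline{\cD(f_1,f_2)}$ and use \eqref{eq:sarkozy}.
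\end{proof}

\begin{corollary}\label{cor:L2}
Let $g,f_1,f_2$ be supported on $[\pm N]$, with $f_1,f_2$ $1$-bounded and $\|g\|_2\le1$. If $|\sum_xg(x)\cD(f_1,f_2)(x)|\ge\delta N$, then $\|\wh g\|_\infty\gtrsim N$.
\end{corollary}
\begin{proof}
Let $Tg(x)=\E_yg(x-2y^2)f_1(x-y^2)$, so that $\|Tg\|_2\gg\delta$. By Hausdorff--Young and the bound on $\int|\wh\mu|^4$, both $T$ and $T^*$ map $L^2$ to $L^4$ with norm $\lesssim1$. By interpolation with $L^\infty$, they map $L^r$ to $L^{2r}$ with norm $\lesssim1$ for $r\ge2$.

Fix $j$ with $r=4^j\ge2C+4$, where $C$ is as in Theorem~\ref{thm:U2}. Put $g_1=(T^*T)^jg$. Then $\|g_1\|_r\lesssim1$, and $\|Tg_1\|_2\ge\|Tg\|_2^{2j+1}\gtrsim1$. Let $g_2=g_11_{|g_1|\le A}$, where $A$ is a large power of $\log N/\delta$. Then $\|Tg_2\|_2\ge\|Tg_1\|_2/2$. Theorem~\ref{thm:U2}, applied to $g_2/A,f_1,\overline{Tg_2}/A$, gives $\|\wh{g_2}\|_\infty\gtrsim A^{-2C}N$. Also $\|g_1-g_2\|_1\lesssim A^{1-r}$. The implied exponents do not depend on $A$, so a suitable $A$ gives $\|\wh{g_1}\|_\infty\gtrsim N$. Now apply \eqref{eq:sarkozy} and its reflection a total of $2j$ times.
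\end{proof}

\section{The periodic model}\label{sec:model}

\begin{proposition}\label{prop:transfer}
Let $f_0,f_1,f_2$ be $1$-bounded and supported on $[\pm N]$, with $\max\supp f_1<\min\supp f_2$. Then $|\Lambda_{\nu-\nu_E}(f_0,f_1,f_2)|\ll N^2E^{-c}$ for an absolute constant $c>0$.
\end{proposition}
\begin{proof}
Write $\cD_\tau(x)=N^{-1}\sum_d\tau(d)f_1(x+d)f_2(x+2d)$. Only $d\in[2N]$ contribute. Let $Q=N^{1/100}$ and $g=\cD_{\nu-\nu_Q}$. Lemma~\ref{lem:circle} and Parseval give $\|\wh g\|_\infty\ll N^{1-c}$. Lemma~\ref{lem:tail} gives $\|\cD_{\nu_Q-\nu_E}\|_2\ll N^{1/2}E^{-c}$. Since $m,E=N^{o(1)}$, it follows that $\|g\|_2\le N^{1/2+o(1)}$. Now
\[\|g\|_2^2=\langle g,\cD_\nu\rangle-\langle g,\cD_{\nu_E}\rangle-\langle g,\cD_{\nu_Q-\nu_E}\rangle.\]
The second term is $O(N^{1-c'})$, because $\int|\wh{\cD_{\nu_E}}|\ll E^2$. So is the first. To see this, expand $\sqrt n\,1_{[2N]}(d)$ and the sum over $b$ in characters of $d$, and absorb the characters into $f_1,f_2$. Then transport $g,f_1,f_2$ to $m\Z,m\Z+1,m\Z+2$, and apply Corollary~\ref{cor:L2} with $3mN$ in place of $N$. All losses here are $N^{o(1)}$. We conclude that $\|g\|_2\ll N^{1/2}E^{-c}$, and the same bound follows for $\cD_{\nu-\nu_E}$.
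\end{proof}

The next lemma bounds a dyadic piece of $\nu_E$ in terms of absolute values of Fourier transforms. For a single prime, its first step is a standard use of Cauchy--Schwarz and Weil's bound; compare \cite{BC}.

\begin{lemma}\label{lem:operator}
Let $w\le Q<Q'\le\min(2Q,E)$, and let $\tau$ be the part of \eqref{eq:model} with $Q<q\le Q'$. For real $1$-bounded $f_i$ supported on $[\pm N]$,
\[|\Lambda_\tau(f_0,f_1,f_2)|\ll Q^{-\kappa/4}\int_\T\big(|\wh{f_0}(\theta)|^2+|\wh{f_2}(\theta)|^2\big)\Sigma(2\theta)^{1/2}\,d\theta+\frac{N^2}E,\]
where $\Sigma(\theta)=\sum_{\zeta\in\Xi,\,q(\zeta)\le N^{1/10}}q(\zeta)^{-1/2+\kappa}|\wh{f_1}(\theta+\zeta)|^2$.
\end{lemma}
\begin{proof}
Let $P$ be the product of the primes $\ell\le2Q$ not dividing $m$, and let $\Gamma=\frac1P\Z/\Z$. Write $\tau(d)=\sum_{\xi\in\Gamma}\tau_\xi e(\xi d)$. Given $b\colon\Gamma\to\mathbf C$, define the matrix $\cM(\xi,\xi')=\tau_{\xi-\xi'}b(\xi+\xi')$.

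\smallskip\noindent\textbf{Step 1: An estimate modulo $P$.}
Put $\beta=Q^{-\kappa/3}\log Q$. We claim that
\begin{equation}\label{eq:finite}
\|\cM a\|_2^2\ll\beta^2\sum_{\xi,\zeta\in\Gamma}|a(\xi)|^2q(\zeta)^{-1/2+\kappa}|b(2\xi+\zeta)|^2.
\end{equation}
By Mellin inversion, $\tau$ is an integral of mass $O(\beta)$ of the functions $\prod_{\ell\mid P}(1+\ell^s\chi_\ell)$ with $\operatorname{Re}s=\kappa/3$. It suffices to prove \eqref{eq:finite}, without $\beta^2$, for such a product. Put $g_1(x)=\sum b(\xi)e(-\xi x)$ and $g_2(x)=\sum a(\xi)e(\xi x)$. Then
\[\|\cM a\|_2^2=\E_{x,d,h\bmod P}\Delta_hg_1(x+d)\Delta_{2h}g_2(x+2d)\prod_{\ell\mid P}k_\ell(d,h),\qquad k_\ell(\cdot,h)=\Delta_h(1+\ell^s\chi_\ell).\]
Let $\rho=\ell^{-1/2+\kappa}$ and write
\[k_\ell=(1-\rho)\cdot1+\tfrac\rho2k'_\ell(h)+\tfrac\rho2k''_\ell(d,h),\qquad k'_\ell=1+\tfrac2\rho(\E_dk_\ell-1),\quad k''_\ell=1+\tfrac2\rho(k_\ell-\E_dk_\ell).\]
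Gauss sums and Weil's bound show that $\chi_\ell$ and $\Delta_h\chi_\ell$ have Fourier coefficients $O(\ell^{-1/2})$ at nonzero frequencies. As $\ell>w$, all Fourier coefficients of $k'_\ell$ and of $k''_\ell(\cdot,h)$ have size at most $1$.

For each $\ell$, choose one of $1,k'_\ell,k''_\ell$ at random with the indicated probabilities. Let $P'$ and $P''$ be the products of the primes making the second and third choices. Expand $g_i=\sum_\xi g_{i,\xi}(x\bmod P'')e(\xi x)$ with $q(\xi)\mid P/P''$. Averaging modulo $P/P''$ leaves a sum over pairs $(\xi_1,\xi_2)$ with $q(\xi_1+2\xi_2)\mid P'$. By Parseval modulo $P''$, each term is at most
\[\E_h\|\Delta_hg_{1,\xi_1}\|_{L^2}\|\Delta_{2h}g_{2,\xi_2}\|_{L^2}\le\|g_{1,\xi_1}\|_{L^2}^2\|g_{2,\xi_2}\|_{L^2}^2.\]
The total is at most $\sum_\xi\sum_{q(\zeta)\mid P'P''}|a(\xi)|^2|b(2\xi+\zeta)|^2$. Taking expectations proves \eqref{eq:finite}. The same bound holds for the transpose of $\cM$.

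\smallskip\noindent\textbf{Step 2: Truncating the denominators.}
With $b(\xi)=\wh{f_1}(-2\theta-\xi)$, we have
\[\Lambda_\tau(f_0,f_1,f_2)=\int_0^{1/P}\sum_{\xi,\xi'\in\Gamma}\cM(\xi,\xi')\wh{f_0}(\theta+\xi)\wh{f_2}(\theta+\xi')\,d\theta.\]
Replace $b$ by zero wherever $|b|<N/E^3$. This costs $O(N^2/E)$. Let $D$ be the diagonal matrix with entries $\Sigma(2\theta+2\xi)$, omitting those $\xi$ for which this vanishes, and let $\cM_1=D^{-1/4}\cM D^{-1/4}$. It remains to prove $\|\cM_1\|\ll Q^{-\kappa/4}$.

Consider a ball $\mathcal B=\{\xi:q(\xi-\xi_0)\le N^{1/30}\}$. The restriction of $\cM$ to $\mathcal B$ involves only the values of $b$ on $\mathcal B+\mathcal B$. So by \eqref{eq:finite}, the restrictions of $\cM D^{-1/2}$ and $D^{-1/2}\cM$ have norm $O(\beta)$. By the three lines theorem, so does that of $\cM_1$.

Let $R=\lfloor\log N/(60\log2Q)\rfloor$. Since $\cM(\xi,\xi')=0$ unless $q(\xi-\xi')\le2Q$, the column $\xi_0$ of $(\cM_1^*\cM_1)^R$ can be computed inside $\mathcal B$. Its entries are therefore $O(\beta)^{2R}$. By the large sieve, $b$ has $O(E^6)$ nonzero values on $\mathcal B+\mathcal B$, so this column has $O(E^8)$ nonzero entries. Schur's test gives $\|\cM_1\|\ll E^{4/R}\beta=Q^{o(1)}\beta$.
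\end{proof}

\section{Spread functions}\label{sec:spread}

\subsection{Choosing the Bohr set}
A \emph{refinement} of $B$ is a regular Bohr set obtained by multiplying the modulus by an integer at most $\exp(L^5)$, adding at most $L^{4+\eps}$ frequencies, and multiplying the radius by a number in $[\exp(-L^\eps),1]$. Put $B^\flat=B_{\exp(-L^{1+\eps})}$.

\begin{proposition}\label{prop:bohr}
Let $S\subseteq[N]$ with $|S|\ge4e^{-L}N$. There are $m$ as in Section~\ref{sec:notation}, $a\in\Z$, $\alpha\ge e^{-L}$, and a regular Bohr set $B$ of modulus $1$, rank at most $L^6$ and length $X\in[N/m,N]$, with the following properties.
\begin{enumerate}
\item The function $f(x)=1_S(mx+a)/\alpha$ is supported on $[\pm N]$ and $\E_Bf=1$. For every refinement $V$ of $B$, both $f*\mu_V$ and $f*\mu_{2\cdot V}$ are at most $1+\eta$.
\item We have $|B^\flat|\ge X\exp(-O(L^{6+2\eps}))$.
\item For all $T\le N^{1/3}$, the set $\Ann(B^\flat)$ has at most $2T^\gamma$ points in $\frac1T\Z/\Z$.
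\end{enumerate}
\end{proposition}
\begin{proof}
For a Bohr set of modulus $r$ and length $X\ge r$, put $\vol(B)=r|B^\flat|/X\le3$. Let $\alpha(B)$ be the largest density of $S$ on a translate of $B$.

We first describe how to \emph{clean} a regular Bohr set $V$ of modulus $r$ and rank $d\le L^6$. Let $U=(V^\flat)_{L^{-7}/4}$ and $\beta=\mu_U\circ\mu_U$. Choose $T_0\le N^{1/2}$ to maximize $T_0^{1-\gamma}\beta(T_0r\Z)$. Let $B=(V\cap T_0r\Z)_\delta$ be regular, with $\delta\in[L^{-7}/2,L^{-7}]$. By (B3), $\alpha(B)\ge(1-o(1))\alpha(V)$. The restriction of $\beta$ to $T_0r\Z$ is supported on $B^\flat$, so $|B^\flat|\ge T_0^{\gamma-1}|U|$. Hence
\begin{equation}\label{eq:clean}
\vol(B)\ge T_0^\gamma L^{-O(d)}\vol(V).
\end{equation}
Normalize this restriction and rescale it to a measure $\beta'$ on $\Z$. Then $\wh{\beta'}\ge0$, and maximality gives $\sum_{\xi\in\frac1T\Z/\Z}\wh{\beta'}(\xi)=T\beta'(T\Z)\le T^\gamma$ for $T\le N^{1/2}/T_0$. By (B2), the rescaled $B$ satisfies the bound in (3) for these $T$.

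Start with a regular Bohr set of rank $1$, length $N$, radius about $1/10$ and modulus $8\prod_{\ell\le w}\ell$, and clean it. As long as some refinement $V$ of the current set $B$, or its dilate $2\cdot V$, has density greater than $(1+\eta)\alpha(B)$, pass to that set and clean it. There are $O(L)$ rounds. Throughout, the rank is $O(L^{5+\eps})$ and the radius is at least $\exp(-O(L^{1+\eps}))$. By (B1) and \eqref{eq:clean}, a round multiplies $\vol$ by at least $T_0^\gamma\exp(-O(L^{5+2\eps}))$. As $\vol\le3$, we find inductively that $\sum\log T_0\ll L^{6+3\eps}$. So the modulus stays below $e^{O(w)}$, and $\vol(B)\ge\exp(-O(L^{6+2\eps}))$. Finally, divide $B$ by its modulus $m$.
\end{proof}

Fix these objects. Let $B^0=B$, and let $B^{i+1}=(B^i)_\delta$ be regular with $\delta\in[L^{-20}/2,L^{-20}]$. \emph{All indices $i$ below are $O(\log L)$.} Put $A_i=\Ann(B^i)$ and $A_\infty=\Ann(B_{\exp(-L^\eps)})$. By (B2), any sum of at most $L^2$ elements of $A_i$ lies in $A_{i+1}\subseteq A_\infty$. Let $\lambda_i$ be the $\lceil L^8\rceil$-fold convolution of $\mu_{B^{i+1}}$, and put $\beta_i=\mu_{B^i}*\lambda_i$. Then
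\begin{equation}\label{eq:window}
\supp\beta_i\subseteq B^{i-1},\qquad|\wh{\beta_i}|\le|\wh{\lambda_i}|\le2^{-L^8}\text{ outside }A_{i+2}.
\end{equation}
We call a quantity \emph{negligible} if it is $O(N^{O(1)}2^{-L^8})$.

\begin{lemma}\label{lem:few}
Uniformly for $Q\le N^{1/3}$, there are at most $Q^{o(1)}$ points $\xi\in\Xi\cap A_\infty$ with $q(\xi)\le Q$. Those other than $0$ have $q(\xi)\ge\exp(L^{1+\eps})$.
\end{lemma}
\begin{proof}
Any sum of at most $\exp(L^{1+\eps}/2)$ points of $A_\infty$ lies in $\Ann(B^\flat)$. Applying Proposition~\ref{prop:bohr}(3) to the multiples of $\xi$ gives the second claim. By (2) and the large sieve, $\Ann(B^\flat)$ contains at most $e^D$ rationals of denominator at most $N^{1/3}$, where $D\ll L^{6+2\eps}$. So we may assume that $L^{1+\eps}\le\log Q\le L^{6+3\eps}$.

Choose a power of two $n$ with $n\log Q\asymp L^{6+3\eps}$. Place $n$ of the points to be counted at the leaves of a binary tree. For a node $v$, let $T_v$ be the least common multiple of the denominators below $v$. It has $o(w)$ prime factors, all greater than $w$. So a random combination of the points below $v$, with coefficients in $[w]$, has denominator exactly $T_v$ with positive probability. Label each internal node by such a combination.

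All labels lie in $\Ann(B^\flat)$. There are at most $e^D$ choices at the root, and at most $2T_v^\gamma$ at each child of a labelled node $v$. The product of the $T_v$ on any level is at most $Q^n$. Thus the number of $n$-tuples is at most $e^D4^nQ^{2\gamma n\log_2n}=Q^{o(n)}$.
\end{proof}

\subsection{Sifting}
Call a finitely supported $G\colon\Z\to[0,e^L]$ \emph{spread} if $G*\mu_V\le1+\eta$ for every refinement $V$ of $B$. This implies
\begin{equation}\label{eq:mass}
\|G\|_1\le2|\supp G+V|.
\end{equation}
Translates and restrictions of $f(x)$, $f(2x)$ and $f(2x+1)$ are spread. Call a probability measure $\mu$ \emph{admissible} if $\|\mu\|_\infty|\supp\mu+B'|\le e^{O(L^2)}$ for some $B'=B^i\cap r\Z$ with $r\le\exp(L^5)$.

The following lemma is an $\ell^n$ version of Raghavan's iterated sifting argument \cite{Rag}.

\begin{lemma}\label{lem:sift}
Fix an integer $n\ge2$. If $G$ is spread and $\mu$ is admissible, then $\|G*\mu\|_n^n\le(1+5\eta)^n\|G\|_1$.
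\end{lemma}
\begin{proof}
Put $\Phi(\mu)=\|G*\mu\|_n^n/\|G\|_1\le e^{(n-1)L}$, and suppose that $\Phi(\mu)\ge1$. Let $\Omega=\supp\mu$. While some probability measure $\mu'$ on $\Omega$ has $\|\mu'\|_\infty\le e^{2L}\|\mu\|_\infty$ and $\Phi(\mu')\ge2\Phi(\mu)$, replace $\mu$ by $\mu'$. This happens $O(L)$ times, so afterwards $\|\mu\|_\infty|\Omega+B'|\le e^D$ with $D\asymp L^2$.

Let $\phi=G*\mu$ and $\Psi(h)=\|G\|_1^{-1}\sum_y\prod_{j\le n}G(y-h_j)$. For $h\sim\mu^{\otimes n}$ we have $\E\Psi=\Phi(\mu)$ and
\[\E\Psi^2=\|G\|_1^{-1}\sum_y\phi(y)^n\Phi(\mu_y),\qquad\mu_y=G(y-\cdot)\mu/\phi(y).\]
The terms with $\phi(y)\ge e^{-L}$ contribute at most $2\Phi(\mu)^2$, and the others at most $1$. Thus $\Psi'=\min(\Psi/\Phi(\mu),3/\eta)$ has mean at least $1-\eta$. It is invariant under diagonal translation.

Next we use Croot--Sisask sampling \cite{CS}. Let $k$ be a large constant, and let $B''=B'_\delta$ be regular with $\delta\asymp1/L$. Call $v\in\Omega^s$ \emph{good} if $\E_{j\in[s]}\Psi'(v_j,\cdot)$ is within $\eta/(6k)$ of $\E_{h_1\sim\mu}\Psi'(h_1,\cdot)$, in $L^{nD}$ of the uniform measure on $(\Omega+B')^{n-1}$. For a suitable $s\ll D$, the Marcinkiewicz--Zygmund inequality shows that $v\sim\mu^{\otimes s}$ is good with probability at least $1/2$. By the pigeonhole principle, there are $v\in(\Omega+B'')^s$ and $T\subseteq B''$, of density at least $e^{-sD}/2$, such that $v-(t,\ldots,t)$ is good for all $t\in T$. Put
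\[g(z)=\E_h\Psi'(h_1-z,h_2,\ldots,h_n),\qquad g_v(z)=\E_h\E_j\Psi'(v_j-z,h_2,\ldots,h_n).\]
H\"older's inequality gives $|g(z)-g_v(z+t)|\le\eta/(2k)$ for $z\in B'$ and $t\in T$. So $g\ge1-2\eta$ on $kT-kT$. With $\tau=(\mu_T\circ\mu_T)^{*k}$, we get $\sum(\phi*\tau)\phi^{n-1}\ge(1-2\eta)\|\phi\|_n^n$. Hence $\|\phi*\tau\|_n\ge(1-2\eta)\|\phi\|_n$.

We now need the local form of Chang's lemma (see \cite{San}), whose proof we recall. Take a regular $B'''=B''_\delta$ with $\delta\asymp L^{-12}$, and let $\lambda=\mu_{B'''}^{*\lceil L^5\rceil}$ and $\beta=\mu_{B''+\supp\lambda}*\lambda$. Then $\mu_T\le e^{O(L^4)}\beta$. Let $\Theta\subseteq\{|\wh{\mu_T}|\ge1/2\}$ be maximal subject to two conditions: $|\Theta|\le L^5/2$, and $|\wh{\mu_{B'''}}|<1/2$ at every nontrivial $\{0,\pm1\}$-combination of $\Theta$. For suitable unimodular $c_\theta$, the Riesz product $R=\prod_{\theta\in\Theta}(1+\frac14\operatorname{Re}c_\theta e(\theta\cdot))$ has $\E_T\log R\ge|\Theta|/16$, while $\sum R\beta\le2$. So $|\Theta|\ll L^4$. By maximality and (B2), adding $\Theta$ to $B'''$ and shrinking the radius gives a refinement $V$ with $\wh{\mu_V}=1+o(1)$ wherever $|\wh{\mu_T}|\ge1/2$.

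The measure $\tau-\tau*\mu_V$ has mass at most $2$ and Fourier transform at most $2\cdot4^{-k}$. By Riesz--Thorin, it acts on $\ell^n$ with norm at most $\eta$ once $k$ is large. Therefore
\[(1-3\eta)\|\phi\|_n\le\|G*\mu_V\|_n\le(1+\eta)\|G\|_1^{1/n}.\qedhere\]
\end{proof}

\begin{corollary}\label{cor:grid}
Fix $n\ge2$. If $k=O(L)$, the functions $G_1,\ldots,G_k$ are spread, and $\mu$ is admissible, then
\[\sum_{y\in\Z^k}\Big(\E_{h\sim\mu}\prod_{j\le k}G_j(y_j+h)\Big)^n\le(1+6\eta)^{nk}\prod_{j\le k}\|G_j\|_1.\]
\end{corollary}
\begin{proof}
Induct on $k$. Fix $y_1,\ldots,y_{k-1}$, and let $a$ be the $\mu$-mean of $\prod_{j<k}G_j(y_j+\cdot)$. If $a\ge e^{-2L}$, then tilting $\mu$ by this product gives an admissible measure, and the sum over $y_k$ is at most $(1+5\eta)^na^n\|G_k\|_1$. Otherwise that sum is trivially at most $e^{-L}a\|G_k\|_1$. Finally, $\sum a=\prod_{j<k}\|G_j\|_1$.
\end{proof}

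\subsection{The main term}
\begin{lemma}\label{lem:mainterm}
There are restrictions $F_0,F_1,F_2$ of $f$ to translates of $B^1,B^2,B^1$ respectively, with $\max\supp F_1<\min\supp F_2$, such that $\Lambda_1(F_0,F_1,F_2)\ge\frac12|B^1||B^2|$.
\end{lemma}
\begin{proof}
This is the argument of \cite{KM,BS1}; here $O(\eta)$ has an absolute implied constant. Let $t=10\max B^1$. By (B3), there is $x$ such that the means of $f$ on $x-t+B^1$, $x+B^2$ and $x+t+B^1$ sum to at least $3-\eta$. Each is at most $1+\eta$, so each is $1+O(\eta)$. Let $F_i$ be these restrictions, translated to the origin for the rest of the proof.

For $i=0,2$ let $g_i=F_i-1_{B^1}$. By regularity and \eqref{eq:mass}, we have $F_i*1_{B^1}=(1+O(\eta))|B^1|$ on $10B^2$. So on that set,
\[F_0*F_2=g_0*g_2+(1+O(\eta))|B^1|,\qquad F_i\circ F_i=g_i\circ g_i+(1+O(\eta))|B^1|.\]
Let $\beta=\mu_{B^3}\circ\mu_{B^3}$ and $k_i(h)=g_i\circ g_i(2h)/|B^1|$. Corollary~\ref{cor:grid}, applied with $n=2$ to $F_i(2x)$ and $F_i(2x+1)$, gives $\|1+k_i\|_{L^{p/\eta}(\beta)}\le1+O(\eta)$. All $\beta$-moments of $k_i$ are nonnegative, so $\binom{p/\eta}p\|k_i\|_{L^p(\beta)}^p\le(1+O(\eta))^{p/\eta}$. Thus $\|k_i\|_{L^p(\beta)}=O(\eta)$.

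Since $\wh\beta\ge0$, Cauchy--Schwarz in Fourier space gives the same bound for every translate of $k(h)=g_0*g_2(2h)/|B^1|$. As $\mu_{B^2}\le2\mu_{B^2+2B^3}*\beta$, we get $\|k\|_{L^p(\mu_{B^2})}=O(\eta)$. By H\"older's inequality and $F_1\le e^p$,
\[\Lambda_1(F_0,F_1,F_2)=\sum_hF_1(h)\,F_0*F_2(2h)=(1+O(\eta))|B^1||B^2|.\qedhere\]
\end{proof}

\section{Rational translates of the spectrum}\label{sec:max}

\begin{proposition}\label{prop:max}
Let $\sigma$ be a sum of five measures of the form $M^{-1}|\wh G(\theta)|^2d\theta$, each with $G$ spread and $|\supp G+B^3|\le M$. For $1\le Q\le N^{1/10}$,
\[X_Q:=\int\Big(\sum_{\xi\in\Xi,\,q(\xi)\le Q}\sigma(\theta+\xi+A_6)\Big)^{1/2}d\sigma(\theta)\ll Q^{1/4-\kappa}.\]
\end{proposition}

The measure $\sigma$ is symmetric, and has mass at most $10e^L$ by \eqref{eq:mass}. By Lemma~\ref{lem:few}, no point lies in more than $Q^{o(1)}$ of the sets $\xi+A_6$. This settles the case $Q>e^{20L}$, so assume that $Q\le e^{20L}$.

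\subsection{Removing rational frequencies}
For a set $I$ of primes, let $\Gamma_I(Z)$ consist of those $\xi\in\Xi$ for which $q(\xi)\le Z$ and all prime factors of $q(\xi)$ lie in $I$. Form $\cP$ by selecting each prime $\ell\le Q$, $\ell\nmid m$, independently with probability $\ell^{-\kappa}$. Call $\cP$ \emph{good} if $\Gamma_\cP(N^{1/3})\cap A_\infty=\{0\}$.

Given that a fixed $\xi$ lies in $\Gamma_\cP(Q)$, the probability that $\cP$ is not good is at most $\sum_\zeta(Q/q(\zeta))^\kappa$, summed over the nonzero points in Lemma~\ref{lem:few}. This is $o(1)$. So if $\Sigma(\theta)$ is the sum in the definition of $X_Q$, and $\Sigma_\cP(\theta)$ is its restriction to $\Gamma_\cP(Q)$, then $\Sigma\le2Q^\kappa\E1_{\rm good}\Sigma_\cP$. Since $\Sigma_\cP\le\Sigma$, we may fix a good $\cP$ with
\begin{equation}\label{eq:goodP}
X_Q\le2Q^\kappa\int\Sigma_\cP^{1/2}d\sigma.
\end{equation}

All moduli in the rest of this section are squarefree products of primes in $\cP$. We freely use three consequences of goodness and \eqref{eq:window}. The sets $\xi+A_i$ with $\xi\in\Gamma_\cP(N^{1/6})$ are disjoint. The transforms $\wh{\lambda_i}$ and $\wh{\beta_i}$ are negligible on $\Gamma_\cP(N^{1/3})\setminus\{0\}$. Finally, for a modulus $t\le N^{1/3}$, the set $\supp\beta_i+B^{i+1}$ has at most $3|B^i|/t$ elements in each class modulo $t$; to see this, convolve a slightly larger set with $\lambda_i$.

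Put $\vartheta(q)=L^{-\omega(q)}q^{-2\kappa}$.

\begin{lemma}\label{lem:relations}
Let $r\le e^{L^3}$ be a modulus. For $j\le p$, let $G_j$ be spread with $|\supp G_j+(B^i\cap r\Z)|\le M_j$, and let $\sigma_j=M_j^{-1}|\wh{G_j}|^2d\theta$. Then
\[\sum_{\substack{\zeta\in\Gamma_\cP(N^{1/10})\\(q(\zeta),r)=1}}\vartheta(q(\zeta))\,(\sigma_1*\cdots*\sigma_p)\big(\zeta+\tfrac1r\Z+A_i\big)\le e^{O(p)}.\]
\end{lemma}
\begin{proof}
Each $\sigma_j$ has mass at most $2e^L$, so by disjointness the terms with $\omega(q(\zeta))>pL$ contribute at most $1$. Let $\beta=r1_{r\Z}\beta_{i+1}$, so that $|\wh\beta|\ge1/2$ on $\frac1r\Z+A_i$. For $y\in\Z^p$ put $F_y(h)=\prod_jG_j(y_j+h)$. Plancherel's theorem gives
\[(\sigma_1*\cdots*\sigma_p)\big(\zeta+\tfrac1r\Z+A_i\big)\le\frac4{M_1\cdots M_p}\sum_y|\wh{F_y\beta}(\zeta)|^2,\]
and at most $M_1\cdots M_p$ vectors $y$ contribute. Let $K_y$ be the maximum of $s^{1-\kappa}\sum_{h\equiv u\,(s)}F_y(h)\beta(h)$, over residues $u$ and moduli $s$ coprime to $r$ with $\omega(s)\le pL$. Each class modulo $s$ has $\beta$-mass $(1+o(1))/s$, and conditioning $\beta$ on it gives an admissible measure. Corollary~\ref{cor:grid} with $n=\lceil3/\kappa\rceil$ therefore gives
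\[\frac1{M_1\cdots M_p}\sum_yK_y^n\le e^{O(p)}\sum_ss^{1-\kappa n}\le e^{O(p)}.\]
By Lemma~\ref{lem:level}, applied with $K=\max(1,K_y)$, the terms with $\omega(q(\zeta))=k\le pL$ contribute at most $e^{O(p)}(Cp)^k/k!$. Sum over $k$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:max}}
Put $K=Q^{1/(12+8\eps)+\kappa}$. All primes in $\cP$ exceed $w$, so $\vartheta(q)\ge K^{-2}$ for every modulus $q\le Q$.

\smallskip\noindent\textbf{Step 1: Random sets of primes.}
Let $I\subseteq\cP$ contain each $\ell$ independently with probability $\rho_\ell=\ell^{-1/3-2\kappa}$. Note that $p\rho_\ell\le\vartheta(\ell)$. Define $c(\theta,I)\ge0$ by taking $c^2$ proportional to $\sum_{\xi\in\Gamma_I(Q)}\sigma(\theta+\xi+A_6)$, with $\E_Ic^2=1$. (Put $c=0$ if $\Sigma_\cP(\theta)=0$.) Weighting the law of $I$ by $c^2$ amounts to adjoining to $I$ the prime factors of an independent random modulus $q\le Q$.

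For $0\le j\le J=\lceil\log_2L\rceil$, let
\[Z_j=\exp(2^jL^3),\qquad\Sigma_j(\theta,I)=e^{-2L}+\sigma(\theta+\Gamma_I(Z_j)+A_{10j+6}),\qquad Y_j=\int\E_Ic\,\Sigma_j^{1/2}d\sigma.\]
By disjointness, $\E_Ic\,\Sigma_0^{1/2}\ge Q^{-1/6-\kappa}\Sigma_\cP^{1/2}$. We shall prove that
\begin{equation}\label{eq:goal}
\int\E_Ic\,\Sigma_j\Sigma_{j+1}^{-1/2}d\sigma\ll K\qquad(0\le j<J).
\end{equation}
Cauchy--Schwarz then gives $Y_j^2\ll KY_{j+1}$. Since $Y_J\ll e^{2L}$, it follows that $Y_0\ll K$. By \eqref{eq:goodP}, $X_Q\ll Q^{1/6+2\kappa}K$. This suffices, because $1/(12+8\eps)\le1/12-5\kappa$.

\smallskip\noindent\textbf{Step 2: Duality.}
Write $Z=Z_j$, $i=10j+6$ and $\beta=\beta_{i+1}$. The term $e^{-2L}$ in $\Sigma_j$ contributes $O(1)$ to \eqref{eq:goal}. For each of the five functions $G$, put $V_x(\theta)=\sum_yG(x+y)\beta(y)e(-\theta y)$. Then $\int_{\theta+A_i}|\wh G|^2\le2\sum_x|V_x(\theta)|^2$, and at most $M$ values of $x$ contribute. So we may fix $G$ and $x$, write $V=V_x$, and prove \eqref{eq:goal} with $\Sigma_j$ replaced by $\sum_{\xi\in\Gamma_I(Z)}|V(\theta+\xi)|^2$.

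Bessel's inequality gives $\sum_{\xi\in\Gamma_\cP(Z)}|V(\theta+\xi)|^2\le2e^{2L}$. So for each $\theta$, the inequality
\begin{equation}\label{eq:gap}
\sum_{\xi\in\Gamma_I(Z),\ q(\xi)>Z^{1/2}}|V(\theta+\xi)|^2\le Z^{-1/12}
\end{equation}
fails with probability at most $2e^{2L}Z^{-1/12}$. The pairs $(\theta,I)$ for which it fails contribute $o(1)$, and we omit them from all integrals below. Define
\[\phi_{\theta,I}(u)=\sum_{\xi\in\Gamma_I(Z)}V(\theta+\xi)e(\xi u),\qquad g(y)=\int\E_Ic\,\Sigma_{j+1}^{-1/2}\phi_{\theta,I}(y)e(\theta y)\,d\sigma(\theta).\]
By symmetry $g$ is real. The quantity to be bounded equals $\sum_y\beta(y)G(x+y)g(y)$. As $G\le e^p$ and $G*\beta\le2$, this is $\ll\|g\|_{L^p(\beta)}$.

\smallskip\noindent\textbf{Step 3: Expanding the moment.}
Expand $\sum\beta g^p$, using variables $(\theta_a,I_a)_{a\le p}$. Write $c_a,\Sigma^{(a)},\phi_a$ for the corresponding values of $c,\Sigma_{j+1},\phi$, and let $I_*=\bigcup I_a$. By \eqref{eq:window} and disjointness, up to a negligible error,
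\[\Big|\sum_y\beta(y)\prod_a\phi_a(y)e(\theta_ay)\Big|\le1_{\mathcal R}\,\E_u\prod_a|\phi_a(u)|.\]
Here $\mathcal R$ is the event $\sum\theta_a\in\Gamma_{I_*}(Z^p)+A_{i+3}$, and $u$ is uniform modulo $\prod_{\ell\in\cP}\ell$.

Let $r$ be the product of the primes lying in at least three of the $I_a$, and let $r_a$ be the product of those among them in $I_a$. Every other prime affects at most two of the $\phi_a$. Applying Cauchy--Schwarz one prime at a time, we get
\[\E_u\prod_a|\phi_a|\le\E_{u\bmod r}\prod_ab_a,\qquad b_a^2=\E\big[|\phi_a|^2\bigm|u\bmod r_a\big].\]
Hence $\sum\beta g^p\le1+(\mathcal I_1\mathcal I_2)^{1/2}$, where
\[\mathcal I_1=\int\E\,1_{\mathcal R}\prod_ac_a^2\,d\sigma^{\otimes p},\qquad\mathcal I_2=\int\E\,1_{\mathcal R}\,\E_{u\bmod r}\prod_a\frac{b_a^2}{\Sigma^{(a)}}\,d\sigma^{\otimes p}.\]
Under the law weighted by $\prod c_a^2$, Step 1 shows that a given $\zeta$ lies in $\Gamma_{I_*}(Z^p)$ with probability at most $K^{2p}\vartheta(q(\zeta))$. Lemma~\ref{lem:relations}, with modulus $1$, gives $\mathcal I_1\le e^{O(p)}K^{2p}$. It remains to show that $\mathcal I_2\le e^{O(p)}$.

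\smallskip\noindent\textbf{Step 4: Large $r$.}
Let $V^{t,u}(\theta)=\sum_{q(\xi)\mid t}V(\theta+\xi)e(\xi u)$. This is $V$ with $\beta$ replaced by $t1_{u+t\Z}\beta$. M\"obius inversion gives
\begin{equation}\label{eq:b}
b_a^2=\sum_{\substack{\xi\in\Gamma_{I_a}(Z)\\(q(\xi),r)=1}}\Big|\sum_{\substack{t\mid r_a\\tq(\xi)\le Z}}\ \sum_{t'\mid t}(-1)^{\omega(t/t')}V^{t',u}(\theta_a+\xi)\Big|^2.
\end{equation}
Bessel's inequality for each pair $(t,t')$ yields $b_a\le2e^L3^{\omega(r_a)}$. Moreover
\[\E\,r^\kappa\prod_a9^{\omega(r_a)}\le\prod_{\ell>w}\big(1+O(p^3\ell^{-1-5\kappa})\big)=\exp(o(L^3)).\]
So the event $r>\exp(L^3/20)$ contributes at most $\exp(O(L^2)+o(L^3)-\kappa L^3/20)\le1$ to $\mathcal I_2$.

\smallskip\noindent\textbf{Step 5: Small $r$.}
Now let $r\le\exp(L^3/20)$. By \eqref{eq:gap} and Cauchy--Schwarz, the terms of \eqref{eq:b} with $q(\xi)>Z^{1/2}$ total at most $r_aZ^{-1/12}\le e^{-2L}$. Each other term equals $|V^{r_a,u}(\theta_a+\xi)|^2$.

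Let $G_a$ be the restriction of $G(x+\cdot)$ to $\supp\beta\cap(u+r_a\Z)$. Put $M_a=3|B^{i+1}|/r_a$ and $\sigma_a=M_a^{-1}|\wh{G_a}|^2d\theta$. Since $\beta=\mu_{B^{i+1}}*\lambda_{i+1}$, Cauchy--Schwarz and Plancherel give
\[|V^{r_a,u}(\theta)|^2\le3r_a\int|\wh{\lambda_{i+1}}(\theta'-\theta)|^2d\sigma_a(\theta').\]
The measure $\sigma_a$ is $\frac1{r_a}$-periodic, so this is at most $3\sigma_a(\theta+\frac1{r_a}\Z+A_{i+3})$ plus a negligible error. By disjointness,
\[b_a^2\le3\sigma_a(\theta_a+U_a)+2e^{-2L},\qquad U_a=\Gamma_{I_a}(Z)+A_{i+3}.\]
If $\theta_a\in\theta'+U_a$, then $\Sigma^{(a)}\ge e^{-2L}+\sigma(\theta'+U_a)$. Fubini's theorem therefore gives, for every Borel set $W\subseteq\T$,
\[\int_W\frac{b_a^2}{\Sigma^{(a)}}\,d\sigma(\theta_a)\le\sigma_a'(W+U_a),\qquad\sigma_a'=3\sigma_a+2\sigma.\]
Apply this for each $a$ in turn. For fixed $(I_a)$ and $u$, the integral in $\mathcal I_2$ is at most
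\[(\sigma_1'*\cdots*\sigma_p')\big(\Gamma_{I_*}(Z^{2p})+A_{i+4}\big).\]
The measures $\sigma_a'$ depend only on $u$ and $r_1,\ldots,r_p$. Conditionally on these, the primes $\ell\nmid r$ lie in $I_*$ independently, each with probability at most $p\rho_\ell\le\vartheta(\ell)$. So the conditional expectation is $e^{O(p)}$, by Lemma~\ref{lem:relations} with $i+4$ in place of $i$. This proves \eqref{eq:goal}.\qed

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

Suppose that $|S|\ge4e^{-L}N$. Take $m,B,f$ from Proposition~\ref{prop:bohr} and $F_0,F_1,F_2$ from Lemma~\ref{lem:mainterm}. Note that $|B^i|\ge NE^{-o(1)}$ and $e^L=E^{o(1)}$. Define
\[d\sigma=\Big(\frac{|\wh{F_1}|^2}{2|B^2|}+\sum_{i\in\{0,2\}}\sum_{j\in\{0,1\}}\frac{|\wh{F_{ij}}|^2}{2|B^1|}\Big)d\theta,\qquad F_{ij}(x)=F_i(2x+j).\]
This measure satisfies the hypotheses of Proposition~\ref{prop:max}. For $i=0,2$, the image of $|\wh{F_i}|^2d\theta$ under doubling is $\sum_j|\wh{F_{ij}}|^2d\theta$.

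Split $F_1=\sum_xF^x$, where $F^x=F_1\beta_4(\cdot-x)$. There are at most $2|B^2|$ nonzero pieces, each bounded by $e^L/|B^4|$. Up to a negligible error, $\sum_x|\wh{F^x}(\theta)|^2\le2|B^2|\sigma(\theta+A_6)$.

By \eqref{eq:model}, $\nu_E-1$ is a sum of dyadic parts with $Q\ge w$. Apply Lemma~\ref{lem:operator} to each part and each $F^x$, and use Cauchy--Schwarz in $x$. This gives
\[\frac{|\Lambda_{\nu_E-1}(F_0,F_1,F_2)|}{|B^1||B^2|}\ll w^{-\kappa/4}\int\Big(\sum_{\substack{\xi\in\Xi\\q(\xi)\le N^{1/10}}}\frac{\sigma(\theta+\xi+A_6)}{q(\xi)^{1/2-\kappa}}\Big)^{1/2}d\sigma(\theta)+o(1).\]
Splitting $q(\xi)$ dyadically and using Proposition~\ref{prop:max}, we see that the integral is $\ll\sum_{j\ge0}2^{-j\kappa/2}\ll1$. Together with Lemma~\ref{lem:mainterm} and Proposition~\ref{prop:transfer}, this yields
\[\Lambda_\nu(F_0,F_1,F_2)\ge\big(\tfrac12-o(1)\big)|B^1||B^2|-O(e^{3L}N^2E^{-c})>0.\]
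Hence $S$ contains a three-term progression with difference $md$, where $d\ge1$ and $md+1$ is a square. Since $L=(\log N)^{1/(6+6\eps)}\ge(\log N)^{1/6-\eps}$, the theorem follows.\qed

\appendix
\section{Circle method estimates}\label{sec:circle}

If $\ell\mid m$, then $(y^2-1)/m$ is equidistributed in $\Z_\ell$ as $y$ ranges over the solutions of $y^2\equiv1\pmod m$. This is Hensel's lemma, using $8\mid m$ when $\ell=2$.

Let $\ell\nmid m$, and write $v$ for the $\ell$-adic valuation. The component of conductor $\ell^a$ in the density of squares is
\[s_a(n)=\#\{y\bmod\ell^a:y^2\equiv n\}-\#\{y\bmod\ell^{a-1}:y^2\equiv n\}\qquad(a\ge1),\]
and $s_0=1$. Explicitly, $s_{2j}=\ell^j1_{v(n)\ge2j}-\ell^{j-1}1_{v(n)\ge2j-1}$ for $j\ge1$, and $s_{2j+1}=\ell^j1_{v(n)\ge2j}\big(\frac{n/\ell^{2j}}\ell\big)$.

Multiply the density by $(1-\ell1_{\ell\mid n})/(\ell-1)$. Its components become $s_0'=0$, $s_a'=-s_a$ for $a\ge2$, and $s_1'=(1+s_1)(1-\ell1_{\ell\mid n})/(\ell-1)$. The component of conductor $q$ in $\nu_Q$, for $q\le Q$, vanishes unless $(q,m)=1$. In that case it is a sum, over squarefree $b\mid q$ with $b\le E$, of products over $\ell^a\,\|\,q$. The factor at $\ell$ is $s_a'$ if $\ell\mid b$ and $s_a$ otherwise. When $q\le E$, every squarefree $b\mid q$ occurs, which gives \eqref{eq:model} with $\chi_\ell=s_1+s_1'$. In general, Gauss sums give $|\mathfrak S(\xi)|\ll q(\xi)^{-1/3}$.

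\begin{lemma}\label{lem:circle}
For $Q=N^{1/100}$, we have $\sup_\theta|\sum_{d\in[2N]}(\nu-\nu_Q)(d)e(-\theta d)|\ll N^{1-c}$.
\end{lemma}
\begin{proof}
Suppose that $\|\theta-\xi\|_\T\le Q^5/N$ for some $\xi$ with $q(\xi)\le Q$. Then the sums with $\nu$ and with $\nu_Q$ both equal $\mathfrak S(\xi)\wh{1_{[2N]}}(\theta-\xi)+O(N^{2/3})$. For $\nu$, this follows by splitting $y$ into classes modulo $mbq(\xi)$ and summing by parts. For $\nu_Q$, it follows from the $Q^{-2}$-separation of the frequencies. For all other $\theta$, the sum with $\nu_Q$ is $O(N/Q^3)$. The sum with $\nu$ is $O(N^{1-c})$ by Weyl's inequality, since $m,E=N^{o(1)}$.
\end{proof}

\begin{lemma}\label{lem:tail}
Let $Q=N^{1/100}$ and $\tau=\nu_Q-\nu_E$. If $f_1,f_2$ are $1$-bounded and supported on $[\pm N]$, then $\sum_x|\sum_d\tau(d)f_1(x+d)f_2(x+2d)|^2\ll N^3E^{-c}$.
\end{lemma}
\begin{proof}
Write $\Delta_h\tau(d)=\sum_\xi K(h,\xi)e(\xi d)$. The left side equals
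\[\sum_{|h|\le2N}\sum_{q(\xi)\le Q^2}K(h,\xi)\Psi_\xi(h),\qquad\Psi_\xi(h)=\wh{\Delta_hf_1}(\xi)\wh{\Delta_{2h}f_2}(-\xi).\]
We have $\int|\wh{\Psi_\xi}|\ll N^2$. Hence $\sum_{q(\zeta)\le Q}|\wh{\Psi_\xi}(\zeta)|\ll N^3$, by the $L^1$ sampling inequality for trigonometric polynomials of degree $O(N)$. As a function of $h$, $K(h,\xi)$ has Fourier coefficients $O(E^{-2/3})$, supported on these $\zeta$. So the terms with $q(\xi)\le E^{1/4}$ contribute $O(N^3E^{-1/6})$.

The large sieve gives $\sum_\xi|\Psi_\xi(h)|\ll N^2$, so for the other terms it suffices to bound $K$ pointwise. The term $h=0$ is harmless. For $h\ne0$, let $h_\ell=\ell^{v(h)}$ if $v(h)\ge2$, and $h_\ell=1$ otherwise. By the Chinese remainder theorem, $K(h,\xi)$ is a sum of products of local factors
\[K_\ell=\E_{n\in\Z_\ell}s(n)\tilde s(n+mh)e(\xi_\ell n),\]
up to unimodular constants. Here $s\in\{s_a,s_a'\}$, $\tilde s\in\{s_{a'},s_{a'}'\}$, and $q(\xi_\ell)$ is the $\ell$-part of $q(\xi)$. Say $a\ge a'$. Then $K_\ell=0$ unless $q(\xi_\ell)\mid\ell^a$, and $|K_\ell|\le1$ by Cauchy--Schwarz. We also have the following.
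\begin{itemize}
\item If $a=1$, then $K_\ell\ll\ell^{-1/2}$ when $\xi_\ell\ne0$, by Weil's bound. Also $K_\ell\ll1/\ell$ when $\xi_\ell=0$ and $\ell\nmid h$.
\item If $a\ge2$, $\xi_\ell=0$ and $\ell\nmid h$, then $K_\ell=0$. Indeed, either the conductors differ or the supports are disjoint.
\item If $a\ge2$, then $K_\ell\ll h_\ell\ell^{-a/3}$. For this, use $\E|s|\ll\ell^{-a/3}$, the support condition $v(n)\ge a-1$, and the bound $\ell^{\lfloor v(\cdot)/2\rfloor}$ on $|s|$ and $|\tilde s|$. If $a\ge v(h)+2$, then $|\tilde s(n+mh)|\le h_\ell$ on the support of $s$. If $a=2$ and $v(h)=1$, one of the two factors is at most $1$ at each $n$. Otherwise the claim follows from $|K_\ell|\le1$.
\end{itemize}
In the last case we deduce $K_\ell\ll h_\ell^{1/4}\ell^{-a/12}$. Summing over all local choices, we obtain
\[|K(h,\xi)|\ll(\log N)^{O(1)}q(\xi)^{-1/14}\prod_{\ell\mid h}Ch_\ell^{1/4}.\]
The product has mean $(\log N)^{O(1)}$ over $0<|h|\le2N$, which completes the proof.
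\end{proof}

\section{A level-$k$ inequality}

Inequalities of the following kind are due to Keller, Lifshitz, and Marcus \cite{KLM} on product spaces, and to Green and Sawhney \cite{GS} on intervals. We need one for a general measure with small rational Fourier coefficients. Put $D=pL$.

\begin{lemma}\label{lem:level}
Let $\cP$ be a set of primes $\ell\le e^{20L}$ not dividing $m$, and let moduli be squarefree products of its elements. Let $\beta\ge0$ have mass at most $2$, with $\wh\beta$ negligible on $\Gamma_\cP(e^{L^4})\setminus\{0\}$. Let $0\le F\le e^D$ and $K\ge1$. Suppose that $s\sum_{h\equiv u\,(s)}F(h)\beta(h)\le Ks^\kappa$ for all $u$ and all moduli $s$ with $\omega(s)\le D$. Then, for $0\le k\le D$,
\[\sum_{\omega(s)=k}s^{-2\kappa}\sum_{q(\zeta)=s}|\wh{F\beta}(\zeta)|^2\le K^2\frac{(CD)^k}{k!},\]
where $s$ runs over moduli and $C$ is an absolute constant.
\end{lemma}
\begin{proof}
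Let $W_0=1$. For $k\ge1$, let $W_k$ be least with the following property. Whenever $\omega(t)+k\le D$, the left side is at most $W_kK^2t^{2\kappa}$ after we replace $\beta$ by any $t1_{u+t\Z}\beta$ and restrict to $(s,t)=1$. To bound $W_k$, we write the argument for $t=1$. The general case is the same, with $Kt^\kappa$ in place of $K$.

Let $\psi_s(u)=s^{-2\kappa}\sum_{q(\zeta)=s}\wh{F\beta}(\zeta)e(\zeta u)$ and $\psi=\sum_{\omega(s)=k}\psi_s$. Choose an even $n\in[D/k,3D/k]$. The left side equals $\sum F\psi\beta\le Ke^k\|\psi\|_{L^n(\beta)}$. Expanding the moment gives $\|\psi\|_{L^n(\beta)}\le1+2\|\psi\|_n$, where the last norm is over uniform $u$ modulo $\prod_{\ell\in\cP}\ell$. Symmetrization and Bonami's inequality (see \cite[\S10.4]{OD}) give Bourgain's square function estimate
\[\|\psi\|_n^2\le(4n)^k\|Y\|_{n/2},\qquad Y=\sum_s\psi_s^2.\]

Suppose that $\omega(t)=j\le k$. M\"obius inversion writes the sum over $q(\zeta)=ts'$ as a signed sum of $2^j$ corresponding sums for the measures $t'1_{u+t'\Z}\beta$ with $t'\mid t$. Hence
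\[\sum_{s:\,t\mid s}\E[\psi_s^2\mid u\bmod t]\le4^jK^2W_{k-j}.\]
Now expand $\E Y^{n/2}$, and sum over one factor at a time, conditioning on the primes in the remaining factors. There are at most $2D$ such primes. Therefore $\|Y\|_{n/2}\le K^2\sum_j(8D)^jW_{k-j}/j!$, and so
\[W_k^2\le\frac{(C_0D)^k}{k!}\sum_{j=0}^k\frac{(8D)^j}{j!}W_{k-j}\]
for an absolute constant $C_0\ge4$. Take $C=2C_0$ and induct on $k$. If $W_k>(CD)^k/k!$, the binomial theorem bounds the last sum by $(1+8/C)^kW_k\le2^kW_k$. This gives $W_k\le(CD)^k/k!$, a contradiction.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AS} D. Altman and M. Sawhney, \emph{On polynomial progressions via transference}, arXiv:2506.13010.
\bibitem{Beh} F. A. Behrend, \emph{On sets of integers which contain no three terms in arithmetical progression}, Proc. Nat. Acad. Sci. USA 32 (1946).
\bibitem{BS1} T. F. Bloom and O. Sisask, \emph{The Kelley--Meka bounds for sets free of three-term arithmetic progressions}, Essent. Number Theory 2 (2023).
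\bibitem{BS2} T. F. Bloom and O. Sisask, \emph{An improvement to the Kelley--Meka bounds on three-term arithmetic progressions}, arXiv:2309.02353.
\bibitem{BC} J. Bourgain and M.-C. Chang, \emph{Nonlinear Roth type theorems in finite fields}, Israel J. Math. 221 (2017).
\bibitem{BGS} B. Bychawski, B. G{\l}owacki, and I. Spyrydonov, \emph{Further bounds in the polynomial Szemer\'edi theorem}, arXiv:2610.12032.
\bibitem{CS} E. Croot and O. Sisask, \emph{A probabilistic technique for finding almost-periods of convolutions}, Geom. Funct. Anal. 20 (2010).
\bibitem{Gow} W. T. Gowers, \emph{A new proof of Szemer\'edi's theorem}, Geom. Funct. Anal. 11 (2001).
\bibitem{GS} B. Green and M. Sawhney, \emph{New bounds for the Furstenberg--S\'ark\"ozy theorem}, arXiv:2411.17448.
\bibitem{GT} B. Green and T. Tao, \emph{An inverse theorem for the Gowers $U^3(G)$ norm}, Proc. Edinb. Math. Soc. 51 (2008).
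\bibitem{HB} D. R. Heath-Brown, \emph{The ternary Goldbach problem}, Rev. Mat. Iberoamericana 1 (1985).
\bibitem{KLM} N. Keller, N. Lifshitz, and O. Marcus, \emph{Sharp hypercontractivity for global functions}, arXiv:2307.01356.
\bibitem{KM} Z. Kelley and R. Meka, \emph{Strong bounds for 3-progressions}, FOCS 2023.
\bibitem{KMTT} B. Krause, H. Mousavi, T. Tao, and J. Ter\"av\"ainen, \emph{Quantitative bounds for sets lacking polynomial progressions with shifted prime difference}, arXiv:2608.19525.
\bibitem{KKL} N. Kravitz, B. Kuca, and J. Leng, \emph{Corners with polynomial side length}, arXiv:2407.08637.
\bibitem{Lov} S. Lovett, \emph{The analytic rank of tensors and its applications}, Discrete Anal. (2019).
\bibitem{OD} R. O'Donnell, \emph{Analysis of Boolean functions}, Cambridge University Press, 2014.
\bibitem{OAI} OpenAI, \emph{A power saving for square-difference-free sets}, preprint (2026), github.com/openai/math.
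\bibitem{Pel} S. Peluse, \emph{Bounds for sets with no polynomial progressions}, Forum Math. Pi 8 (2020).
\bibitem{PSS} S. Peluse, A. Sah, and M. Sawhney, \emph{Effective bounds for Roth's theorem with shifted square common difference}, arXiv:2309.08359.
\bibitem{Pre} S. Prendiville, \emph{Quantitative bounds in the polynomial Szemer\'edi theorem: the homogeneous case}, Discrete Anal. (2017).
\bibitem{Rag} R. Raghavan, \emph{Improved bounds for 3-progressions}, arXiv:2603.27045.
\bibitem{San} T. Sanders, \emph{Additive structures in sumsets}, Math. Proc. Cambridge Philos. Soc. 144 (2008).
\bibitem{TV} T. Tao and V. Vu, \emph{Additive combinatorics}, Cambridge University Press, 2006.
\end{thebibliography}
\end{document}
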